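\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand\Rs{{\mathbb R}}
\newcommand\supp{\operatorname{supp}}
\newcommand\ddiv{\operatorname{div}}
\newcommand\curl{\operatorname{curl}}
\newcommand\re{\operatorname{Re}}
\newcommand\dd{\partial}
\newcommand\ep{\varepsilon}
\newcommand\An{{\mathcal A}}
\newcommand\CC{{\mathcal C}}
\newcommand\EE{{\mathcal E}}
\newcommand\LL{{\mathcal L}}
\newcommand\NN{{\mathcal N}}
\newcommand\PP{{\mathcal P}}
\newcommand\So{{\mathcal S}}
\newcommand\XX{{\mathcal X}}
\newcommand\YY{{\mathcal Y}}

\begin{document}

\title[A steady flow which need not stay steady]{A compactly supported steady Euler flow which need not stay steady}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a steady incompressible Euler flow in $\Rs^3$ which has compact support and is the initial value of a continuum of solutions of the unforced Euler equation. All these solutions have finite energy and belong to $C^\alpha$ for every $\alpha<1$. We also show that every smooth compactly supported axisymmetric velocity field is a $C^\alpha$ limit of initial data with more than one such solution.
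\end{abstract}

\maketitle

\section{Introduction}

An ideal fluid filling $\Rs^3$ moves according to the equation
\begin{equation}
\dd_t u+(u\cdot\nabla)u=-\nabla p,\quad \ddiv u=0. \label{euler}
\end{equation}
Gavrilov \cite{G} found a smooth time-independent solution with compact support; see \cite{CLV}\cite{DEP}\cite{EF} for later constructions. Such a flow has to stay steady, because a Lipschitz solution is determined by its initial value. It is natural to ask whether a H\"older condition would be enough.

For exponents $\alpha<\frac13$, convex integration destroys uniqueness \cite{I}\cite{DRS}. The examples of Vishik \cite{V} reach every $\alpha<1$ but need an external force, and the unforced problem in $L^2\cap C^\alpha$, $\frac13\le\alpha<1$, is listed as open in \cite{CFMS}. In the plane it was solved very recently by Choi \cite{Ch} and Coiculescu \cite{Co}; see also Hou, Qin, Song and Zhang \cite{H1}. In \cite{Co} one of the two solutions is a steady circular vortex.

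Planar flows have infinite energy in $\Rs^3$, and we have not found a finite energy example in the literature. Bending a planar vortex into a ring does not give a steady flow with compact support, because such a flow must have swirl \cite{JX}. Swirl, in turn, breaks the transport law for the vorticity on which the existence of rough solutions rests. Our aim is to get around both obstacles.

Call a solution of \eqref{euler} on $[0,T]$ \emph{almost Lipschitz} if
$$u\in C([0,T];L^2\cap C^\alpha),\qquad \nabla u,\ \dd_tu\in L^\infty([0,T];L^p)$$
for all $\alpha<1$ and $2\le p<\infty$. It then satisfies \eqref{euler} almost everywhere.

\medskip
{\bf Theorem 1} \emph{Let $\CC\subset\Rs^3$ be a circle. Every neighbourhood of $\CC$ contains the support of a steady almost Lipschitz flow $u_0$, smooth off $\CC$, with the following property. For some $T>0$, equation \eqref{euler} has a continuum of almost Lipschitz solutions on $[0,T]$ with initial value $u_0$. All of them conserve energy and helicity.}
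\medskip

The flow is axisymmetric, and its swirl is kept away from $\CC$. In a meridional plane, $\CC$ is surrounded by infinitely many nested unstable vortices, each turning slightly faster than the next larger one. A disturbance is handed outwards from vortex to vortex by resonance, and arrives from infinitely small scales in finite time. In the last section we show that the same loss of uniqueness occurs arbitrarily close to any smooth compactly supported axisymmetric field.

The picture of such a cascade goes back to Lorenz \cite{L}; see \cite{CP}\cite{H2} for cascades in the Navier--Stokes equation. We claim no priority for planar non-uniqueness. What is needed here, and proved from scratch, is a version which uses no symmetry and survives an arbitrary Lipschitz drift. An unstable planar vortex was used as the cross-section of a ring, with a force, in \cite{ABC}. At the outer edge of the steady flow we follow Enciso and Fern\'andez \cite{EF}: a non-Lipschitz nonlinearity gives compact support, and the amount of swirl is adjusted to balance the curvature.

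\section{An unstable vortex}

We identify $\Rs^2$ with $\mathbb C$, use polar coordinates $r,\theta$, and write $K(y)=y^\perp/(2\pi|y|^2)$.

\subsection{Linear equation}

For a radial function $\Omega$ put
$$\zeta_*(r)=1+\frac1{r^2}\int_0^r\Omega(t)\,t\,dt,\qquad U=y^\perp+K*\Omega=\zeta_*y^\perp,$$
and for $k\ge1$
$$(T_k\vartheta)(r)=k\zeta_*(r)\vartheta(r)+\frac12\int_0^\infty\min\left(\frac rt,\frac tr\right)^k\Omega'(t)\vartheta(t)\,dt .$$

\medskip
{\bf Lemma 1}
There are $r_0\in(0,\frac1{10})$ and a smooth radial $\Omega$ supported in $4r_0\le r\le1.9$, with $|\Omega|\le\frac23$ and $\int\Omega\,dy=0$, such that the following holds on $C^1[3r_0,3]$. The operator $iT_2$ has an algebraically simple eigenvalue $\lambda$ with $a=\re\lambda>0$. The rest of its spectrum, and the spectrum of $iT_k$ for $k\ne2$, lie in the half-plane $\re z\le a/4$. The eigenfunction $\vartheta_*$ satisfies
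\begin{equation}
\int r^{2}\,\Omega'\vartheta_*\,dr\neq0,\qquad \int r^{-2}\,\Omega'\vartheta_*\,dr\neq0. \label{nonzero}
\end{equation}

\begin{proof}
We smooth a piecewise constant vortex, as in \cite{CFMS}. Let $M$ be smooth and nondecreasing, with $M=0$ on $(-\infty,-1]$ and $M=1$ on $[1,\infty)$. For small $w>0$ put $r_0=w/5$ and
$$\Omega=\sum_{j=1}^3 e_jM\left(\frac1w\log\frac r{R_j}\right),\quad (e_j)=\left(\tfrac23,-1,\tfrac13\right),\quad (R_j)=\left(w,1,\sqrt{3-2w^2}\right).$$
The mean is zero because $\sum e_jR_j^2=0$.

The operator $T_k$ is a real multiplication plus a compact operator, so its nonreal spectrum consists of eigenvalues. The corresponding generalized eigenfunctions are smooth and are determined by their values where $\Omega'\ne0$. We may therefore work in $L^2(|\Omega'|dr)$. The support of $\Omega'$ lies in three intervals, on each of which $\Omega'$ has one sign. If the interaction between different intervals is dropped, $T_k$ becomes self-adjoint, and the dropped part has norm at most $(2/3)^k$. This takes care of large $k$, uniformly in $w$.

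Now fix $k$ and use the coordinate $w^{-1}\log(r/R_j)$ on the $j$th interval. The Hilbert space no longer depends on $w$, and $T_k-k$ converges in norm as $w\to0$. On functions with zero mean on each interval the limit is a real multiplication. On functions constant on each interval it is the direct sum of the number $\frac13$ and the matrix
$$\frac12\begin{pmatrix}\frac{2k}3-1&3^{-1-k/2}\\ -3^{-k/2}&\frac13\end{pmatrix}.$$
The discriminant of this matrix is $\frac19\left((k-2)^2-3^{1-k}\right)$, which is negative only for $k=2$. The spectral assertions follow for small $w$.

Finally, let $\Theta(r)=\int\min(r/t,t/r)^2\,\Omega'\vartheta_*\,dt$. Then $\Theta\not\equiv0$ and
$$\Theta''+\frac1r\Theta'-\frac4{r^2}\Theta=-\frac4r\Omega'\vartheta_*,\qquad \Theta=2(-i\lambda-2\zeta_*)\vartheta_*.$$
This is a regular linear equation for $\Theta$, so $\Theta$ vanishes on no interval. Looking at large and at small $r$ we get \eqref{nonzero}.
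\end{proof}

Fix a smooth radial $\chi$ with zero mean, equal to $1$ for $r\le4r_0$ and to $0$ for $r\ge1.9$. In what follows $q>1$ is close to $1$, and \emph{we replace $\Omega$ by $\Omega+2(q-1)\chi$}. Thus
$$K*\Omega=(q-1)y^\perp\quad(r\le4r_0),\qquad K*\Omega=0\quad(r\ge1.9),\qquad \tfrac12\le\zeta_*\le\tfrac32.$$
Each $T_k$ depends continuously on $q$, hence so do $\lambda$, $a$, $\vartheta_*$, and \eqref{nonzero} persists. For any fixed finite set of $k$ we have, uniformly in $q$ near $1$ and $s\ge0$,
\begin{equation}
\|e^{isT_k}\|\le Ce^{as},\qquad \|e^{isT_2}r^2-ce^{\lambda s}\vartheta_*\|_{C^1}\le Ce^{as/2}. \label{semi}
\end{equation}
Here $c\ne0$. Indeed, $T_2$ is symmetric for the bilinear form $\int\Omega'\vartheta_1\vartheta_2\,dr$, so $c\int\Omega'\vartheta_*^2\,dr=\int r^2\Omega'\vartheta_*\,dr$.

\subsection{Nonlinear equation}

Denote by $Q[f]=\int y^2f\,dy$ the complex quadrupole moment. Let $f_*$ be the multiple of $r^{-1}\Omega'\vartheta_*e^{-2i\theta}$ with $Q[f_*]=2$, so that $Q[\re(Zf_*)]=Z$ for $Z\in\mathbb C$. Consider a smooth solution $f(y,s)$ of
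$$\dd_sf+(U+w)\cdot\nabla(\Omega+f)=0,\quad w=K*f+K*\mu+B,\quad f(\cdot,0)=\re(Z_0f_*),$$
where the function $\mu(\cdot,s)$ is supported in $r\le r_0$ and $B$ is any vector field. Let $\|\cdot\|$ be the supremum norm on the annulus $\An=\{3r_0\le r\le3\}$, and put
$$D(s)=\|f(\cdot,0)\|+\int_0^s\|w\|\,ds',\qquad I=\|K*\mu\|,\qquad \beta=\|B\|+\|\ddiv w\|.$$

\medskip
{\bf Lemma 2}
There are $D_0,C>0$ independent of $q$, and a number $c_*$ with $C^{-1}\le|c_*|\le C$, such that the following holds as long as $D\le D_0$. No particle travels from $r\le2$ to $r=3$, the function $f$ is supported in $\An$, $|f|\le CD$, and
\begin{equation}
D(s)\le C|Z_0|e^{as}+C\int_0^se^{a(s-s')}(I+\beta+D^2)\,ds', \label{D}
\end{equation}
\begin{multline}
\left|Q[f](s)-e^{\lambda s}\left(Z_0+c_*\int_0^se^{-\lambda s'}Q[\mu]\,ds'\right)\right|\\
\le CD^2+C\int_0^se^{a(s-s')}(\beta+D^2)\,ds'+C\int_0^se^{a(s-s')/2}\,|Q[\mu]|\,ds'. \label{Q}
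\end{multline}

\begin{proof}
The field $U$ is tangent to circles, so a particle in $\An$ changes its radius at speed at most $\|w\|$. Since $\Omega+f$ is constant along trajectories, the first three assertions hold if $D_0<r_0$.

For $\phi=\vartheta(r)e^{ik\theta}$, $k\ge1$, put $T\phi=(T_k\vartheta)e^{ik\theta}$. Integration by parts, together with the Green function of the Laplacian in the $k$th mode, gives
$$\frac d{ds}\int f\phi=i\int f\,T\phi-\int\phi\,(K*\mu+B)\cdot\nabla\Omega+\int f\,(w\cdot\nabla\phi+\phi\ddiv w).$$
For $k=0$ the first term on the right is absent, and $k<0$ follows by conjugation. The last term is at most $C\|\phi\|_{C^1}(DD'+\beta)$. By \eqref{semi} and Duhamel's formula,
$$\left|\int f\phi\right|\le C_\phi\left(|Z_0|e^{as}+\int_0^se^{a(s-s')}(I+\beta+DD')\,ds'\right).$$

The functions $K(y-\cdot)$, $y\in\An$, form a compact set in $L^1(\An)$. Hence there are finitely many $\phi_l$ of the above form, independent of $q$, such that
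$$\|K*f\|\le\frac a2D+\sum_l\left|\int f\phi_l\right|.$$
Insert this into $D'\le\|K*f\|+I+\beta$, integrate, and use
\begin{equation}
\int_0^se^{a(s-s')}DD'\,ds'\le\frac12D^2+\frac a2\int_0^se^{a(s-s')}D^2\,ds'. \label{DD}
\end{equation}
We obtain \eqref{D} with an extra term $CD^2$, which is absorbed if $D_0$ is small.

For \eqref{Q}, apply Duhamel's formula to $\phi=y^2$. The initial value contributes $Z_0e^{\lambda s}$, by the symmetry of $T_2$. The contribution of $\mu$ is given by
$$-\int\vartheta e^{2i\theta}\,(K*\mu)\cdot\nabla\Omega\,dy=\frac i2\,Q[\mu]\int r^{-2}\,\Omega'\vartheta\,dr .$$
So \eqref{Q} follows from \eqref{semi} and \eqref{DD}, with $c_*=\frac{ic}2\int r^{-2}\Omega'\vartheta_*\,dr\ne0$.
\end{proof}

{\bf Remark 1} No derivatives of $f$ are estimated. The combination of a transport bound for the vorticity with a linear bound in a weaker norm is familiar from proofs of nonlinear instability, e.g. \cite{BGS}.

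\section{Some elliptic equations}

In this section and the next one $q$ is fixed, and constants may depend on it. Put
$$A_j=q^j,\qquad \ell_j=\frac1{(j+j_0)!}\qquad(j\ge1),$$
with $j_0$ so large that $\ell_1\le\frac1{100}$ and $6\ell_{j+1}\le r_0\ell_j$. Let $\zeta_0$ be smooth and positive on $[0,1)$, equal to $q$ for $r\le\frac14$ and to $2(1-r^2)^{-2}e^{-1/(1-r^2)}$ for $r\ge\frac12$. Our planar model has angular velocity and stream function
$$\zeta(r)=\zeta_0(r)+\sum_jA_j\left(\zeta_*(r/\ell_j)-1\right),\qquad \psi_0(r)=\int_r^1t\,\zeta(t)\,dt,$$
with $\psi_0=0$ for $r\ge1$. On the annulus $\ell_j\An$ and in the gaps next to it, $\zeta=A_j\zeta_*(r/\ell_j)$. In particular $\zeta>0$, and $\zeta$ grows more slowly than any negative power of $r$ as $r\to0$.

Since $\psi_0$ is strictly decreasing on $[0,1]$, we have
$$-\Delta\psi_0=\Phi(\psi_0)$$
with $\Phi$ smooth on $(0,\psi_0(0))$. For $\frac12\le r<1$ we have $\psi_0=e^{-1/(1-r^2)}$, so on $[0,\psi_0(\frac12)]$
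$$\Phi=-F,\qquad F(t)=4t\left(|\log t|^4-3|\log t|^3+|\log t|^2\right).$$
Choose $\frac12<r_*<r_1<r_2<1$ so close to $1$ that $F'>0$ on $(0,\psi_0(r_*)]$ and
\begin{equation}
\Delta\frac1{1-r}\le\frac{F'(\psi_0)}{1-r}\qquad(r_1\le r<1). \label{barrier}
\end{equation}

Denote $V=\Phi'(\psi_0)$ and $\LL=-\Delta-V$, and let $\LL_k$ be the restriction of $\LL$ to the $k$th angular mode. Note that $\LL_1\psi_0'=0$. On $(0,r_2]$ the functions $r^2V$ and $r\zeta'/\zeta$ are bounded, and for $r\le\frac14$ they vanish outside the annuli $\ell_j\An$. As $\ell_j/\ell_{j+1}\to\infty$,
\begin{equation}
\exp\int_t^rs|V(s)|\,ds\le C\sqrt{r/t},\qquad \zeta(t)\le C\zeta(r)\,r/t\qquad(0<t\le r\le r_2). \label{slow}
\end{equation}
We use the weights
$$W(r)=r^2\zeta^{1/2},\qquad m(r)=r^{1/2}+\sum_j\mathbf 1_{\ell_j\An}(r).$$

\subsection{Ordinary differential equation}

\mbox{}

\medskip
{\bf Lemma 3}
The equation $\LL_2Y=0$ has a positive solution on $(0,r_2]$ such that $Y/|\psi_0'|$ is strictly increasing. There is also $\bar Y\ge Y$ with $\LL_2\bar Y=m$ and $\bar Y\le CW$.

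\begin{proof}
Write $Y=r\zeta\,\Xi$ and $y=\dot\Xi/\Xi$, where the dot means $r\frac d{dr}$. The equation becomes
$$\dot y=3-2y-y^2-2y\,\dot\zeta/\zeta .$$
An interval $[C^{-1},C]$ is invariant for increasing $r$, so there is a solution which stays in it on all of $(0,r_2]$. This gives $Y$. Moreover,
$$r\frac d{dr}\log\left(\zeta^2y\,\frac{\Xi^4}{r^4}\right)=\frac{3(y-1)^2}y\ge0 .$$
The expression under the logarithm is $y\,(Y/W)^4$. Hence $Y(t)/Y(s)\le CW(t)/W(s)$ for $t\le s$. Put
$$\bar Y(r)=Y(r)\left(1+\int_r^{r_2}\frac{ds}{sY^2(s)}\int_0^sY(t)\,m(t)\,t\,dt\right).$$
Then $\LL_2\bar Y=m$, and by \eqref{slow}
$$\frac{\bar Y}W\le C+C\int_0^{r_2}W(t)\,m(t)\,t\int_t^{r_2}\frac{ds}{sW^2(s)}\,dt\le C+C\int_0^{r_2}\frac{m\,dt}{t\,\zeta^{1/2}}.$$
The last integral is finite because $\sum q^{-j/2}<\infty$.
\end{proof}

\subsection{Partial differential equations}

All functions here are even in $x_2$. Let $\XX$ and $\YY$ be the spaces of $C^1$ functions, respectively measurable functions, on the disc $r\le r_2$ with finite norms
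$$\|\phi\|_\XX=\sup\frac{|\phi|+r|\nabla\phi|}W,\qquad \|f\|_\YY=\sup\frac{|f|}m .$$

\medskip
{\bf Lemma 4}
Let $f\in\YY$, and let $d\in C^2(S^1)$ contain only modes $k\ge2$. There is a solution $\phi=\So f+\PP d\in\XX$ of $\LL\phi=f$ whose modes $k\ge2$ at $r=r_2$ are those of $d$. The operators $\So,\PP$ are linear and bounded, and preserve modes. The modes $0$ and $1$ of $\So f$ vanish near the origin if $f$ does. Finally, $\PP\cos k\theta=Y_k\cos k\theta$ with $0\le Y_k\le Y/Y(r_2)$.

\begin{proof}
For $k=0,1$ we solve the Volterra equation
$$\phi_k(r)=-\int_0^r\Gamma_k(r,t)\,(f_k+V\phi_k)\,t\,dt,\qquad \Gamma_0=\log\frac rt,\quad\Gamma_1=\frac12\left(\frac rt-\frac tr\right).$$
Since $0\le\Gamma_k\le r/t$, the iterations converge by \eqref{slow}, and
$$|\phi_k(r)|\le r\int_0^r|f_k(t)|\exp\left(\int_t^rs|V|\,ds\right)dt\le Cr^2\|f\|_\YY .$$

For $k\ge2$ the operator $\LL_k$ has the positive supersolution $Y$, so it obeys the maximum principle. Solve $\LL_k\phi_k=f_k$ on $[t,r_2]$ with $\phi_k(t)=0$ and $\phi_k(r_2)=d_k$. For any finite set of modes, the function $\Sigma=(\sum\phi_k^2)^{1/2}$ satisfies $\LL_2\Sigma\le(\sum f_k^2)^{1/2}$ where it is positive. Therefore
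$$\Sigma\le C(\|f\|_\YY+\|d\|_{C^2})\,\bar Y.$$
As $t\to0$ each $\phi_k$ converges, because it is monotone in $t$ when the data are nonnegative. The same comparison with $Y$ gives the bound on $Y_k$.

We have bounded the mean square of $\phi$ on each circle by $CW^2(\|f\|_\YY+\|d\|_{C^2})^2$. The $W^{2,p}$ estimates on dyadic annuli turn this into the bound in $\XX$.
\end{proof}

For $\ep>0$ put
$$h=1+\ep x_1,\qquad L_\ep\psi=h^{-1}\ddiv(h^{-1}\nabla\psi).$$
For $r_1\le r<1$ we have $V<0$, and by \eqref{barrier} bounded solutions of $\LL\phi=0$ obey the maximum principle there with no condition at $r=1$. So each $e\in C(S^1)$ determines a unique bounded solution equal to $e$ at $r=r_1$. Denote its trace at $r=r_2$ by $\EE e$. The operator $\EE$ is smoothing and preserves modes.

We will use the following case of \cite[Theorem 2.1]{EF}. \emph{Let $\psi\ge0$ be a bounded $H^1$ solution of $\Delta\psi+b\cdot\nabla\psi=c(x)F(\psi)$ in a planar domain, with $b,c$ smooth. Suppose that $F(0)=0$ and $|F^{(j)}(t)|\le C_{j,\eta}t^{1-j-\eta}$ for bounded $t>0$, all $j\ge0$ and all $\eta>0$. Then $\psi$ is smooth.} Our $F$ satisfies these conditions.

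\medskip
{\bf Lemma 5}
Let $\|e\|_{C^1}\le C\sqrt\ep$ with $\ep$ small. The problem
$$L_\ep\psi=F(\psi)\quad(r_1<r<2),\qquad \psi|_{r=r_1}=\psi_0+e,\qquad\psi|_{r=2}=0$$
has a unique solution $\psi^e$ with values in $[0,\psi_0(r_*)]$. It is smooth for $r>r_1$ and vanishes near $r=2$. Its restriction to $r\ge r_2$ depends continuously on $e$ in $C^1$, and the map $e\mapsto\psi^e|_{r=r_2}\in C^2$ is continuous and compact. As $\ep\to0$, uniformly in $e$, we have $\psi^e\to\psi_0$ in $C^1(r\ge r_2)$ and
$$\|(\psi^e-\psi_0)|_{r=r_2}-\EE e\|_{C^2}=o(\sqrt\ep).$$

\begin{proof}
Zero is a subsolution. The function $\bar\psi(x)=\psi_0(r_*x/r_1)$ is a supersolution for small $\ep$, because $\Delta\bar\psi=(r_*/r_1)^2F(\bar\psi)$ and $|\nabla\bar\psi|\le CF(\bar\psi)$. As $F$ is increasing, there is a unique solution, $0\le\psi^e\le\bar\psi$, and $\sup|\psi^e-\psi^{e'}|\le\sup|e-e'|$. It is smooth by the result just quoted.

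The function $\phi=(\psi^e-\psi_0)/\sqrt\ep$ satisfies $L_\ep\phi-\widetilde V\phi=O(\sqrt\ep)$, where $\widetilde V\ge0$ is a difference quotient of $F$. By the maximum principle $\phi$ is bounded. Hence $\psi^e\to\psi_0$ uniformly, and $\widetilde V\to-V$ locally uniformly in $r_1\le r<1$. Interior estimates bound $\psi^e$ in $W^{2,p}(r\ge r_2)$, and $\phi$ in $C^3$ near $r=r_2$. This gives everything except the last formula.

Take any sequence $\ep\to0$ along which $e/\sqrt\ep$ converges uniformly. Every limit point of $\phi$ is a bounded solution of $\LL\phi=0$ in $r_1<r<1$ with the limiting boundary value. Such a solution is unique, and the formula follows.
\end{proof}

\section{The steady flow}

Let $\rho,\varphi,z$ be cylindrical coordinates, and put $x=(\rho-\ep^{-1},z)$, $r=|x|$. Then $h=\ep\rho$, and $x=0$ is a circle $\CC$. An axisymmetric field is written as
$$u=v_1e_\rho+v_2e_z+h^{-1}\gamma\, e_\varphi .$$
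Suppose that $v=-h^{-1}\nabla^\perp\psi$, $\gamma=\gamma(\psi)$, and that $\psi$ solves the Grad--Shafranov equation $L_\ep\psi=H'(\psi)-h^{-2}\gamma\gamma'(\psi)$. Then $u$ is a steady flow with pressure $H(\psi)-\frac12|u|^2$.

For $k=0,1$ let $J_k$ be the solution of $\LL_kJ_k=0$ on $(0,1)$ which is bounded near $r=1$ and has $J_k(r_1)=1$. Thus $J_1$ is a multiple of $\psi_0'$. Take a smooth $\gamma_0\not\equiv0$ supported in a subinterval of $(\psi_0(\frac12),\psi_0(\frac14))$, such that $J_0\ne0$ on the corresponding interval of $r$. For $G=\gamma_0^2$ we have
\begin{equation}
\int J_k\,G(\psi_0)\,r^{k+1}dr\ne0,\qquad k=0,1. \label{J}
\end{equation}
We are going to solve
\begin{equation}
-L_\ep\psi=\Phi(\psi)+\frac\kappa2(h^{-2}-1)\,G'(\psi)+(c_0+c_1x_1)\,G(\psi), \label{GS}
\end{equation}
where the constants $c=(c_0,c_1)$ and $\kappa>0$ are also unknown, together with
\begin{equation}
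\kappa=\int h^{-3}(\dd_2\psi)^2dx\Big/\int h^{-3}G(\psi)\,dx. \label{kappa}
\end{equation}
If $c_1=0$, then \eqref{GS} is the Grad--Shafranov equation with $\gamma=\sqrt\kappa\,\gamma_0$.

\medskip
{\bf Lemma 6}
For small $\ep$ the system \eqref{GS}, \eqref{kappa} has a solution with $c_1=0$. The function $\psi$ is supported in $r<2$, is smooth for $x\ne0$, belongs to $W^{2,p}$ for all $p<\infty$, and $\|\psi-\psi_0\|_\XX\le C\sqrt\ep$.

\begin{proof}
Let $\kappa_0$ be the value of \eqref{kappa} for $\psi=\psi_0$, $h=1$. Consider the parameters
\begin{equation}
\|d\|_{C^2}+|c|\le\sqrt\ep,\qquad \kappa_0/2\le\kappa\le2\kappa_0, \label{ball}
\end{equation}
with $d$ as in Lemma 4.

In the disc $r\le r_2$ put $\psi=\psi_0+\phi$. Multiplied by $h^2$, equation \eqref{GS} reads $\LL\phi=(c_0+c_1x_1)G(\psi_0)+\NN(\phi)$, where
\begin{multline*}
\NN(\phi)=\left[\Phi(\psi)-\Phi(\psi_0)-V\phi\right]+(h^2-1)\left(\Phi(\psi)-\frac\kappa2G'(\psi)\right)-\frac\ep h\dd_1\psi\\
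+(c_0+c_1x_1)\left(h^2G(\psi)-G(\psi_0)\right).
\end{multline*}
If $\|\phi\|_\XX\le C\sqrt\ep$, then
\begin{equation}
\psi(x)=\psi_0(r'),\qquad |r'/r-1|\le C\sqrt\ep\,\zeta(r)^{-1/2}. \label{shift}
\end{equation}
So for $r\le\frac15$ the square bracket vanishes outside the annuli $\ell_j\An$. On $\ell_j\An$ we have $|\Phi''|\le CA_j^{-1}\ell_j^{-4}\le CW^{-2}$, so the bracket is $O(\ep)$. The other terms are $O(\ep r\zeta)$. Thus $\|\NN(\phi)\|_\YY\le C\ep$. The same bounds, with $|\Phi'(\psi)|\le Cr^{-2}$, show that $\NN$ has Lipschitz constant $O(\sqrt\ep)$ from $\XX$ to $\YY$. The contraction principle gives a solution of
$$\phi=\phi^{\rm lin}+\So\NN(\phi),\qquad \phi^{\rm lin}=\PP d+\So\left((c_0+c_1x_1)G(\psi_0)\right),$$
which is continuous in $(d,c,\kappa)$ and satisfies $\|\phi-\phi^{\rm lin}\|_\XX\le C\ep$.

For $r>r_2$ we take $\psi=\psi^e$ with $e=\phi|_{r=r_1}$. If $\psi_0+\phi=\psi^e$ at $r=r_2$, then by the maximum principle the two functions coincide for $r_1\le r\le r_2$, and $\psi$ solves \eqref{GS} everywhere. Write this matching condition as
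$$\mathcal T(d,c)=\mathcal R(d,c,\kappa),\qquad \mathcal T(d,c)=\phi^{\rm lin}|_{r=r_2}-\EE\left(\phi^{\rm lin}|_{r=r_1}\right).$$
The trace of $\So\NN(\phi)$ at $r_2$ has only two modes. Hence, by Lemma 5, $\mathcal R$ is a continuous compact map into $C^2$, of size $o(\sqrt\ep)$.

The operator $\mathcal T$ does not depend on $\ep$, and we claim that it is invertible. On a mode $k\ge2$, comparison with the supersolution $|\psi_0'|$ shows that $\EE$ multiplies by a number between $0$ and $\psi_0'(r_2)/\psi_0'(r_1)$. By Lemmas 3 and 4, $Y_k(r_1)<\psi_0'(r_1)/\psi_0'(r_2)$. So on these modes $\mathcal T$ is an injective compact perturbation of the identity. Suppose that the mode $k\in\{0,1\}$ of $\mathcal T(d,c)$ vanishes. Then $\phi^{\rm lin}_k$ is proportional to $J_k$ on $[r_1,r_2]$. But $r$ times their Wronskian equals, up to sign, $c_k$ times the integral \eqref{J}. Hence $c_k=0$, which proves the claim.

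Now send $(d,c,\kappa)$ to $\mathcal T^{-1}\mathcal R$ and the right-hand side of \eqref{kappa}, where we integrate separately over $r<r_2$ and $r>r_2$. This is a continuous compact map of the set \eqref{ball} into itself. Schauder's theorem gives a solution of \eqref{GS}, \eqref{kappa}. It is in $W^{2,p}$ because $\Phi(\psi)=O(\zeta)$ near the origin.

Finally, multiply \eqref{GS} by $\dd_1\psi$ and integrate over the plane. The terms which depend on $\psi$ alone drop out, and we get
$$\ep\int h^{-3}\left((\dd_2\psi)^2-\kappa G(\psi)\right)dx=-c_1\int\left(\int_0^{\psi(x)}G(t)\,dt\right)dx .$$
By \eqref{kappa}, $c_1=0$.
\end{proof}

Let $u_0$ be the corresponding steady flow. It is almost Lipschitz and smooth off $\CC$. Its support lies within distance $2$ of a circle of radius $\ep^{-1}$, so after rescaling it fits into any given neighbourhood of a given circle.

Define $\Phi_j$ by $\Phi_j(\psi_0(x))=A_j\Omega(x/\ell_j)$, and put $\omega_j^0=h\,\Phi_j(\psi)$. For $r\le\frac1{10}$ there is no swirl, and
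\begin{equation}
\curl u_0=-\Big(2qh+\sum_j\omega^0_j\Big)e_\varphi . \label{core}
\end{equation}
By \eqref{shift}, the smooth functions $\omega_j^0$ satisfy
\begin{equation}
\supp\omega_j^0\subset\{r\le2\ell_j\},\qquad |\omega_j^0(x)-A_j\Omega(x/\ell_j)|\le C_0\,q^{-j/2}A_j . \label{data}
\end{equation}

\medskip
{\bf Remark 2} Nested vortices are much easier to obtain by modulating the flow of \cite{G} with a singular function of the pressure. But then every vortex carries swirl, and we could not control the solution once the small vortices break up.

\section{The cascade}

This section is purely planar. Let $\omega_j^0$ be any smooth functions satisfying \eqref{data}. Suppose that smooth functions $\omega_1,\dots,\omega_N$ on $\Rs^2\times[0,T]$ satisfy
\begin{equation}
\dd_t\omega_j+\ddiv(v\,\omega_j)=0,\qquad v=g+K*\sum_{j\le N}\omega_j,\qquad|\nabla g|\le C_0, \label{planar}
\end{equation}
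for some smooth field $g$. The initial values are $\omega_j^0$ for $j<N$, and
\begin{equation}
\omega_N(x,0)=\omega_N^0(x)+A_N\re(Z_0f_*)(x/\ell_N),\qquad|Z_0|=1/N. \label{kick}
\end{equation}
Denote $\omega_{\ge n}=\sum_{n\le j\le N}\omega_j$ and $b_n=v-K*\omega_{\ge n}$. Define the centres $X_n$ and the complex moments $M^n_k$ by
$$\frac{dX_n}{dt}=b_n(X_n,t),\quad X_n(0)=0,\qquad M_k^n(t)=\frac1{A_n\ell_n^{k+2}}\int(x-X_n)^k\,\omega_{\ge n}\,dx .$$

\medskip
{\bf Lemma 7}
Let $\eta>0$ be sufficiently small, and then let $q$ be sufficiently close to $1$. Define $S$ and $P$ by
$$e^{-a(1-1/q)S}=\eta^{3/2},\qquad a(1-1/q)P=5 .$$
There is $n_1=n_1(\eta,q,C_0,T)$ such that for $n_1\le n\le N$ one can find $t_n<T$ and $z_n\in\mathbb C$, with
$$S\le A_nt_n\le P\log n,\qquad \eta/2\le|z_n|\le2\eta,$$
for which the following holds. Here $\tau=A_n(t-t_n)$.

(a) For $0\le t\le t_n$, the function $\omega_{\ge n}$ is supported in $|x-X_n|\le3\ell_n$, and $|M_k^n|\le3^ke^{a\tau}$ for all $k\ge2$.

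(b) For $-S\le\tau\le0$, we have $|M_2^n-z_ne^{\lambda\tau}|\le\eta^{3/2}e^{a\tau}$.

\begin{proof}
We choose, in this order, a large $C_1$, a small $\eta$, a number $q\le1+\eta^{3/2}$, a large $\Lambda$, and a large $n_1$. Constants $C$ depend on none of these, nor on $C_0$. The symbols $O$ and $o$ refer to $n\to\infty$. They are uniform in $N$ but may depend on the other choices. We argue by downward induction on $n$, treating the first case $n=N$ along with the others. We use the time $s=A_nt$.

\smallskip
\emph{Step 1. The time $t_n$.} If $n=N$, put $Z=Z_0$. If $n<N$, put
\begin{equation}
\delta=\frac{\ell_{n+1}}{\ell_n},\quad s_*=A_nt_{n+1},\quad\sigma=s-s_*,\quad Z=\frac{c_*q\,\delta^4z_{n+1}}{(q-1)\lambda}\,e^{-\lambda s_*}. \label{Z}
\end{equation}
Let $E(s)=|Z|e^{as}$, and define $s_n=A_nt_n$ by $E(s_n)=\eta$. Then $s_N=a^{-1}\log(\eta N)$, while for $n<N$
\begin{equation}
s_n-s_*=\frac4a\log n+O(1),\qquad \delta^4e^{a\sigma}\le C\,\frac{q-1}\eta E\le C\eta^{1/2}E. \label{time}
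\end{equation}
Since $s_*\le q^{-1}P\log(n+1)$, we get $S\le s_n\le P\log n$ in both cases. Put $\nu=q^{-n/5}$. As $|Z|\ge\eta\,n^{-aP}$, we have $\nu e^{\Lambda s}\le n^{-2}E$ on $[0,s_n]$.

\smallskip
\emph{Step 2. The larger vortices.} For $n/2\le j\le n$, let $\hat\omega_j$ solve $\dd_t\hat\omega_j+v\cdot\nabla\hat\omega_j=0$ with initial value $\omega_j(\cdot,0)-\omega_j^0+A_j\Omega(x/\ell_j)$. By \eqref{data} and $|\ddiv v|\le2C_0$, for $s\le s_n$
\begin{equation}
\omega_j-\hat\omega_j=O(q^{-n/4}A_j). \label{noise}
\end{equation}
Both functions are supported in the image of the disc $r\le2\ell_j$ under the flow. In the variables $y=(x-X_j)/\ell_j$ and $A_jt$ write
$$\hat\omega_j=A_j(\Omega+f_j),\qquad\omega_{\ge j+1}=A_j\mu_j,\qquad v-\frac{dX_j}{dt}=A_j\ell_j(U+w_j).$$
This is the setting of Lemma 2. Let $D_j,I_j,\beta_j$ be the corresponding quantities, regarded as functions of $s$, and put
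$$\Sigma_j=\sum_{n/2\le i<j}q^{i-n}D_i .$$

We work on the largest interval $[0,\bar s]\subset[0,s_n]$ on which
\begin{equation}
\begin{gathered}
D_j\le C_1n^{j-n}E+\nu e^{\Lambda s},\qquad|X_{j+1}-X_j|\le\tfrac12r_0\ell_j\qquad(n/2\le j\le n),\\
\supp\omega_{\ge n+1}\subset\{|x-X_{n+1}|\le\tfrac12r_0\ell_n\}.
\end{gathered}\label{boot}
\end{equation}
In Steps 2--4 we improve each of these bounds strictly, which proves that $\bar s=s_n$.

Under \eqref{boot}, each $\mu_j$ is supported in $|y|\le r_0$, each $\omega_{\ge j}$ is supported in $|x-X_j|\le3\ell_j$, and Lemma 2 applies. Also
\begin{equation}
\Sigma_j\le2C_1n^{j-1-n}E+\frac{\nu e^{\Lambda s}}{q-1},\qquad \int_0^s(\Sigma_{n+1}+\nu)\,ds'\le CC_1E\le CC_1\eta . \label{sigma}
\end{equation}

We claim that for $n/2\le j\le n+1$ and $|x-X_j|\le r_0\ell_{j-1}$,
\begin{equation}
|b_j(x)-b_j(X_j)-A_j(x-X_j)^\perp|\le A_n(C\Sigma_j+\nu)\left(|x-X_j|+\ell_{n+1}\right). \label{rot}
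\end{equation}
Indeed, for $n/2\le i<j$ both $x$ and $X_j$ lie within $2r_0\ell_i$ of $X_i$. In that disc $K*\hat\omega_i$ is a rotation with angular velocity $A_{i+1}-A_i$, plus a field with gradient at most $CA_iD_i$. The angular velocities add up to $A_j+O(q^{n/2})$. The rest of $b_j$ is $g$ plus the velocity of a vorticity of size $O(q^{-n/4}A_n)$ in $L^1\cap L^\infty$, by \eqref{noise}. The log-Lipschitz estimate for this velocity loses only a factor $\log(1/\ell_{n+1})=O(n^2)$. This proves \eqref{rot}.

By \eqref{rot} and \eqref{noise}, $\beta_j\le Cq^{n-j}(\Sigma_j+\nu)$. So \eqref{D} gives
\begin{equation}
D_j(s)\le C\int_0^se^{aq^{j-n}(s-s')}\left(I_j+\Sigma_j+\nu+D_j^2\right)ds', \label{Dj}
\end{equation}
with an additional term $CE$ if $j=n=N$.

Next,
$$\frac d{dt}(X_{j+1}-X_j)=b_{j+1}(X_{j+1})-b_{j+1}(X_j)+K*\omega_j(X_j).$$
A rotation does not change the length of a vector. Hence $\ell_j^{-1}|X_{j+1}-X_j|$ grows in $s$ at rate at most $C(\Sigma_{n+1}+\nu)$. By \eqref{sigma} it stays below $CC_1\eta<r_0/4$.

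\smallskip
\emph{Step 3. The smaller vortices.} If $n=N$ then $\mu_n=0$, and \eqref{In} below is trivial. Let $n<N$, and write $M_k=M_k^{n+1}$.

For $\sigma\le0$ we have (a) and (b) at level $n+1$. For $\sigma\ge0$ we use only the bounds
$$\|\omega_{\ge n+1}\|_{L^1}\le CA_n\ell_{n+1}^2,\qquad|K*\omega_{\ge n+1}|\le CA_n\ell_{n+1}.$$
They hold because $|\omega_j|\le CA_j$ and the support of $\omega_j$ has area at most $C\ell_j^2$. By \eqref{rot}, \eqref{sigma} and Gronwall's inequality, the support of $\omega_{\ge n+1}$ stays within $C(1+\sigma)\ell_{n+1}=o(\ell_n)$ of $X_{n+1}$. This improves the last condition in \eqref{boot}. For $k\ge2$ we now have
\begin{equation}
|M_k|\le3^ke^{qa\sigma}\quad(\sigma\le0),\qquad|M_k|\le C^k(1+\sigma)^k\quad(\sigma\ge0). \label{Mk}
\end{equation}

The moment $M_0$ is conserved, and $|M_0|+|M_1(0)|\le\nu$ by \eqref{data}. As $K$ is odd,
$$\frac d{dt}\int(x-X_{n+1})\,\omega_{\ge n+1}\,dx=\int\left(b_{n+1}(x)-b_{n+1}(X_{n+1})\right)\omega_{\ge n+1}\,dx .$$
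So \eqref{rot} and \eqref{sigma} give $M_1=O(E\log n)$.

With $y_*=(X_{n+1}-X_n)/\ell_n$, the complex conjugate of $K*\mu_n$ on $\An$ is
$$\frac q{2\pi i}\sum_{k\ge0}\frac{\delta^{k+2}M_k}{(y-y_*)^{k+1}},$$
and $Q[\mu_n]=q(\delta^4M_2+2y_*\delta^3M_1+y_*^2\delta^2M_0)$. By \eqref{Mk} and \eqref{time},
\begin{equation}
I_n\le C\delta^4|M_2|+O(E/n),\qquad Q[\mu_n]=q\delta^4M_2+O(E/n). \label{quad}
\end{equation}

Now comes the resonance. Put $\bar M=z_{n+1}e^{q\lambda\sigma}$ for $\sigma\le0$ and $\bar M=0$ for $\sigma>0$, and extend $M_2$ by zero to $s<0$. The number $Z$ was chosen so that
$$c_*q\,\delta^4\int_{-\infty}^\infty e^{-\lambda s}\bar M\,ds=Z,\qquad\delta^4\int_{-\infty}^\infty e^{-as}|\bar M|\,ds\le C|Z| .$$
Use (b) for $-S\le q\sigma\le0$, and \eqref{Mk} elsewhere. By the choice of $S$ and $q$,
\begin{equation}
\delta^4\int_{-\infty}^{\bar s}e^{-as}|M_2-\bar M|\,ds\le C\delta^4e^{-as_*}\left(\frac{\eta^{3/2}}{q-1}+1\right)\le C\eta^{1/2}|Z| . \label{res}
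\end{equation}
From \eqref{time} and \eqref{Mk}--\eqref{res} we get
\begin{equation}
I_n\le E,\qquad\int_0^se^{a(s-s')}I_n\,ds'\le CE . \label{In}
\end{equation}

\smallskip
\emph{Step 4. The bounds on $D_j$.} By \eqref{Dj}, \eqref{sigma} and \eqref{In},
$$D_n\le\left(C+CC_1^2\eta+o(1)\right)E\le\tfrac12C_1E .$$

Let $n/2\le j<n$. On the circle $|x-X_{j+1}|=3\ell_{j+1}$ we have
$$|K*\omega_{\ge j+1}|\le CA_j\ell_{j+1}(D_{j+1}+I_{j+1}+\nu),$$
since $K*\Omega$ vanishes there. Outside this circle the field is antiholomorphic and tends to zero, so it decays at least like $|x-X_{j+1}|^{-1}$. As $\ell_{j+1}/\ell_j\le2/n$,
$$I_j\le Cn^{-2}(D_{j+1}+I_{j+1}+\nu).$$
Starting from $I_n\le E$, we obtain $I_j\le n^{j-n-1/2}E+\nu e^{\Lambda s}$. The bracket in \eqref{Dj} is therefore at most
$$3n^{j-n-1/2}E+\frac C{q-1}\,\nu e^{\Lambda s}.$$
The kernel in \eqref{Dj} is at most $e^{a(s-s')/q}$, which grows more slowly than $E$. Hence
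$$D_j\le O(n^{-1/2})\,n^{j-n}E+\frac{C\nu e^{\Lambda s}}{(q-1)(\Lambda-a)} .$$
For large $\Lambda$ and $n$ this is less than half of the bound in \eqref{boot}. Thus $\bar s=s_n$.

\smallskip
\emph{Step 5. The moments.} The support condition in (a) is already known. The moments of $\Omega$ vanish, and those of $\mu_n$ are bounded by Cauchy's formula on $|y|=3$. So
$$|M_k^n|\le C3^k(D_n+I_n+\nu)\le CC_1\eta\,3^ke^{a\tau},$$
which gives (a).

Put $Z_N'=Z_0$, and for $n<N$
$$Z_n'=c_*\int_0^{s_n}e^{-\lambda s}Q[\mu_n]\,ds .$$
By \eqref{quad} and \eqref{res},
\begin{equation}
|Z_n'-Z|\le C\eta^{1/2}|Z| . \label{ZZ}
\end{equation}
So $z_n=Z_n'e^{\lambda s_n}$ satisfies $\eta/2\le|z_n|\le2\eta$.

Let $s_n-S\le s\le s_n$. If $n<N$, then $\sigma\to\infty$ by \eqref{time}. By \eqref{Mk} and \eqref{quad}, each of
$$Q[\mu_n](s),\qquad\int_0^se^{a(s-s')/2}|Q[\mu_n]|\,ds',\qquad\int_s^{s_n}e^{a(s-s')}|Q[\mu_n]|\,ds'$$
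is $o(E)$. We also have $\beta_n=O(E/n)$ and $M_2^n=Q[f_n]+Q[\mu_n]+O(\nu)$. Now \eqref{Q} gives
$$|M_2^n-Z_n'e^{\lambda s}|\le\left(CC_1^2\eta+o(1)\right)E .$$
Since $E=\eta e^{a\tau}$, this implies (b).
\end{proof}

{\bf Remark 3} Almost nothing is known about a vortex after its disturbance has reached the size $\eta$. In \eqref{res} its whole later history is responsible only for the term $1$, whereas its earlier, nearly linear history contributes about $\eta/(q-1)$ on the same scale. This is the reason for taking $q$ close to $1$.

\section{The unsteady flow}

Fix $\eta<10^{-4}$ and $q$ as in Lemma 7. Consider an axisymmetric divergence-free field $u_0\in L^2$ with
\begin{equation}
\curl u_0=\varpi^0-\Big(\sum_j\omega_j^0\Big)e_\varphi,\qquad \varpi^0\in C_0^\infty(\Rs^3). \label{form}
\end{equation}
We assume that, for some $\varrho<1/(5\ep)$, the functions $\omega_j^0$ satisfy \eqref{data} and vanish for $r\ge\varrho$, and that $\varpi^0$ is a constant multiple of $he_\varphi$ for $r\le5\varrho$. By \eqref{core}, the steady flow of Section 4 is of this kind, with $\varrho=\frac1{50}$.

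For large $N$, drop the terms $j>N$ in \eqref{form} and change the $N$th term as in \eqref{kick}. Let $u^N$ be the smooth axisymmetric solution of \eqref{euler} with this initial vorticity. It exists as long as its vorticity is bounded \cite{BKM}. Let $v$ be its meridional part, and define $\omega_j$ by the continuity equation in \eqref{planar}.

\medskip
{\bf Lemma 8}
The solutions $u^N$ exist on a common interval $[0,T]$, and Lemma 7 applies to them with $C_0$ independent of $N$ and $Z_0$. Any sequence of them with $N\to\infty$ has a subsequence which converges in $C([0,T];L^2\cap C^\alpha)$, for all $\alpha<1$. The limit $u$ is an almost Lipschitz solution with initial value $u_0$, and it conserves energy and helicity. Along this subsequence $X_n$ and $M^n_k$ converge uniformly, and their limits on $[0,t]$ are determined by $u|_{[0,t]}$.

\begin{proof}
Since $\ddiv(hv)=0$, the ratio $\omega_j/h$ is transported. The field $he_\varphi$ commutes with every axisymmetric field. Hence each $\omega_je_\varphi$ solves the linear vorticity equation $\dd_t\varpi+[u^N,\varpi]=0$, and so does
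$$\varpi=\curl u^N+\sum_{j\le N}\omega_je_\varphi .$$
As long as $\int\|u^N\|_\infty dt\le\varrho$, the sum $\sum\omega_j$ is supported in $r\le2\varrho$ and is bounded in each $L^p$, $p<\infty$, uniformly in $N$. During the same time $\varpi$ is supported in a fixed ball and equals $\varpi^0$ for $r\le4\varrho$.

Let $\chi_1$ be a smooth axisymmetric function which vanishes for $r\le3\varrho$ and equals $1$ for $r\ge4\varrho$. By the same commutation property,
$$\dd_t\varpi+[\chi_1u^N,\varpi]=0.$$
The Biot--Savart law gives
$$\|u^N\|_\infty+\|\chi_1u^N\|_{C^{1,1/2}}\le C\left(1+\|\varpi\|_{C^{1/2}}\right).$$
So $\|\varpi\|_{C^{1/2}}$ grows at rate at most $C(1+\|\varpi\|_{C^{1/2}})^2$. This gives $T$, independent of $N$ and $Z_0$.

Thus $u^N$ is bounded in $W^{1,p}$, and by \eqref{euler} $\dd_tu^N$ is bounded in $L^p$, for $2\le p<\infty$. Moreover, $u^N$ decays uniformly like the inverse square of the distance. The Arzel\`a--Ascoli theorem gives the limit $u$. At each time $u^N$ converges strongly and $\curl u^N$ weakly in $L^2$, so the two conservation laws pass to the limit.

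In the disc $r\le4\varrho$, the bounded field $g=v-K*\sum\omega_j$ has curl equal to a fixed multiple of $h$, and divergence $-\ep v_1/h$. Both are bounded in $C^{1/2}$, so $g$ is bounded in $C^1(r\le3\varrho)$. Multiply $g$ by a fixed cutoff supported in $r<3\varrho$ and equal to $1$ for $r\le2\varrho$. This does not affect the equations for $\omega_j$, and now \eqref{planar} holds.

The functions $\omega_{\ge n}$ are weakly equicontinuous in time with values in $L^2$. Any limit solves the continuity equation with the limiting field $v$ and initial value $\sum_{j\ge n}\omega_j^0$. For a bounded field in $L^\infty_tW^{1,2}_{\rm loc}$ with bounded divergence, this equation has at most one compactly supported solution in $L^\infty_tL^2$ with a given initial value \cite{DL}. So the limits of $\omega_{\ge n}$ and of $b_n$ are determined by $u$. For fixed $n$ the fields $b_n=g+K*\sum_{j<n}\omega_j$ are uniformly log-Lipschitz, so their limit has unique trajectories. The assertions about $X_n$ and $M_k^n$ follow.
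\end{proof}

Apply Lemma 8 to the steady flow $u_0$, with $Z_0=1/N$. We claim that the limit $u$ is not equal to $u_0$ on any interval $[0,t]$, $t>0$.

Suppose that it is, and take $n\ge n_1$ so large that $Pq^{-n}\log n<t$. Each $\omega_j^0=h\Phi_j(\psi)$ is a stationary solution of the continuity equation for $u_0$. So, on $[0,t]$, the limit of $\omega_{\ge n}$ is $\sum_{j\ge n}\omega_j^0$. Pass to a subsequence along which $t_n$ converges. At the limiting time, (a) gives $|X_n|\le5\ell_n$. A radial function with zero mean has zero quadrupole moment about every point, so \eqref{data} gives
$$|M_2^n|\le CC_0\,q^{-n/2}.$$
On the other hand, (b) gives $|M_2^n|\ge\eta/4$. For large $n$ this is a contradiction.

Now for $0\le t_*\le T$ consider the solution which equals $u_0$ for $t\le t_*$ and $u(\cdot,t-t_*)$ for $t\ge t_*$. It is almost Lipschitz, and $[0,t_*]$ is the largest initial interval on which it equals $u_0$. These solutions are therefore all different, and Theorem 1 is proved.

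\section{Other initial data}

Steadiness was used only at the very end, to recognize that two solutions differ. One can use the phase of the disturbance instead. Below, $\CC$ is a circle about the axis of symmetry.

\medskip
{\bf Theorem 2} \emph{Let $\bar u\in C_0^\infty(\Rs^3)$ be axisymmetric and divergence-free, and let $\alpha<1$. Arbitrarily close to $\bar u$ in $L^2\cap C^\alpha$ there is a field $u_0$, smooth off $\CC$, which is the initial value of two different almost Lipschitz solutions of \eqref{euler}. The vorticities of $u_0$ and $\bar u$ differ only in a prescribed neighbourhood of $\CC$.}

\begin{proof}
Take $\ep^{-1}$ to be the radius of $\CC$. By a cutoff, make $\gamma$ and $h^{-1}\curl v$ constant in a small disc around $x=0$. This changes the vorticity by a bounded amount on a small set. Then add the terms $-\omega_j^0e_\varphi$, where $\omega_j^0=A_j\Omega(x/\ell_j)$ for large $j$ and $\omega_j^0=0$ otherwise. The total change of vorticity is small in a prescribed $L^p$, so the change of velocity is small in $L^2\cap C^\alpha$. The resulting field $u_0$ has the form \eqref{form}.

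Let $Z_0$ run once around the circle $|Z_0|=1/N$. The solution $u^N$ depends continuously on $Z_0$, hence so do the numbers $t_n$, $z_n$ and $Z_n'=z_ne^{-\lambda A_nt_n}$ defined in the proof of Lemma 7. By \eqref{Z} and \eqref{ZZ}, the loops $Z_n'$ and $Z_{n+1}'$ have the same winding number about zero. So this number is $1$ for all $n$.

Fix $n=n_1$. For each $N$ choose one value of $Z_0$ with $Z_n'>0$ and another with $Z_n'<0$. Passing to subsequences, we get solutions $u^\pm$, times $t^\pm=\lim t_n$ and numbers $Z^\pm=\lim Z_n'$, with $Z^-<0<Z^+$.

Suppose that $u^+=u^-$. By Lemma 8 the limit of $M_2^n$ is the same for both sequences. Assume, for instance, that $t^+\le t^-$. By (b), $|M_2^n(t^+)|\ge\eta/4>9e^{-aS}$. So (a), applied to the second sequence, shows that $A_n(t^--t^+)<S$. Then (b) holds at $t^+$ for both sequences:
$$\left|M_2^n(t^+)\,e^{-\lambda A_nt^+}-Z^\pm\right|\le2\eta^{1/2}|Z^\pm| .$$
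The real part of $M_2^n(t^+)e^{-\lambda A_nt^+}$ would be both positive and negative. Hence $u^+\ne u^-$.
\end{proof}

In particular, Gavrilov's flow is a limit of initial data for which uniqueness fails. The solutions in both theorems are local in time and axisymmetric. We do not know whether Theorem 2 holds for fields $\bar u$ without symmetry.

\end{document}
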